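\documentclass[reqno, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{cite}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathbb N}
\newcommand{\U}{\mathcal U}

\begin{document}
\title[The Set-Valued Fixed Point Problem]{The Set-Valued Fixed Point Problem for Superreflexive Spaces and the Kirk--Massa Theorem without Convex Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

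\begin{abstract}
Lim's fixed point theorem for set-valued nonexpansive mappings is extended from uniformly convex spaces to all superreflexive Banach spaces.
More generally, a weakly inward nonexpansive mapping with nonempty compact values, defined on a nonempty bounded closed convex subset of such a space, is shown to have a fixed point.
Neither convexity of the values nor normal structure is assumed.
This settles the superreflexive case of a problem posed by Reich in 1983.
The method also removes convexity of the values from the Kirk--Massa theorem and from the theorem of Dom\'{\i}nguez Benavides and Lorenzo on nearly uniformly convex spaces, and it yields a set-valued version of Maurey's theorem on $c_0$.
An application to common fixed points is included.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Lim states that every compact-valued nonexpansive self-mapping of a nonempty bounded closed convex subset of a uniformly convex Banach space has a fixed point \cite{Lim1974}.
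Reich asked whether the fixed point property of a space for single-valued nonexpansive mappings always passes to set-valued ones \cite{Reich1983}; see \cite{Xu2000,DG2010} for the history of this problem and of its special cases.
The answer is positive under Opial's condition \cite{LamiDozo1973}.
For mappings whose values are also \emph{convex}, fixed points exist when asymptotic centers are nonempty and compact, by a theorem of Kirk and Massa \cite{KirkMassa1990}.
They also exist in nearly uniformly convex spaces \cite{DL2003,DL2004}, in uniformly smooth spaces \cite{DG2007}, and under various inequalities between geometric constants \cite{DKK2006,DDKKP2006,WisnickiWosko2007}.

These geometric conditions all imply weak normal structure, whereas the single-valued theory goes much further.
It covers weakly compact convex subsets of $c_0$ \cite{Maurey1981}, uniformly nonsquare spaces \cite{GLM2006} and, according to a recent preprint, all reflexive spaces \cite{OpenAI2026}.
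To our knowledge, none of these three results has had a set-valued counterpart, and the set-valued problem has been open even for equivalent norms on $\ell_2$.
The obstacle is that $x\mapsto Tx\cap D$ need not be nonexpansive when $T$ is, so the usual reduction to a minimal invariant set $D$ is not available.

In this paper, we solve the problem for all superreflexive spaces (Theorem~\ref{thm:main}).
The values need not be convex, and it suffices that the mapping be weakly inward, a generality known previously in the uniformly convex case \cite{Lim2000}.
In particular, the theorem applies to uniformly nonsquare spaces, to uniformly smooth spaces, and to every equivalent norm on $L_p$, $1<p<\infty$.

Our starting point is the method by which Borzdy\'nski \cite{Borzdynski2026}, building on \cite{Bruck1973,BW2014}, proved Lau's conjecture for elementary amenable groups.
There the solutions of $y=(1-\alpha)x+\alpha Ty$ are used to construct a nonexpansive retraction onto a fixed point set, and each stage of an induction takes place on the retract produced by the preceding one.
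For a set-valued mapping no such retraction need exist, since the fixed point set may consist of two points.
We therefore keep \emph{all} solutions of the corresponding inclusion.
They define compact-valued nonexpansive mappings that act as approximate retractions, and we apply these one after another, each on the range of a much more accurate predecessor.
The result is a discrete Lipschitz path of approximate fixed points.
The new observation is that the asymptotic radius decreases wherever the path can be predicted from its past.
In a superreflexive space, linear extrapolation provides such a prediction at some scale.
No single-valued fixed point theorem for nonexpansive mappings is used.

The same approximate retractions show that convexity of the values is superfluous in the Kirk--Massa theorem and in nearly uniformly convex spaces (Theorem~\ref{thm:km}).
They also give the set-valued form of Maurey's theorem (Theorem~\ref{thm:c0}).
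Since nonconvex values are now allowed, set-valued mappings can be composed with nonexpansive retractions, which leads to a common fixed point theorem (Corollary~\ref{cor:common}).

Reich's problem for arbitrary spaces is not resolved here, and we end with questions about the remaining cases.

\section{Preliminaries}

Let $C$ be a nonempty bounded closed convex subset of a real Banach space $E$.
For $A\subseteq E$, let $\K(A)$ be the family of nonempty compact subsets of $A$, equipped with the Hausdorff metric.
Thus $F\colon C\to\K(E)$ is $\alpha$-Lipschitz precisely when, for all $x,x'\in C$ and $y\in Fx$, there is $y'\in Fx'$ with $\|y-y'\|\leq\alpha\|x-x'\|$.
It is \emph{nonexpansive} if this holds with $\alpha=1$.
We write $\Fix F:=\{x\in C:x\in Fx\}$.

If $F$ is Lipschitz and $A\in\K(C)$, then $F(A):=\bigcup_{x\in A}Fx$ is compact.
Hence Lipschitz mappings from $C$ to $\K(C)$ can be composed, and their Lipschitz constants multiply.

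The \emph{inward set} at $x\in C$ is
$$
	I_C(x):=\{x+t(y-x):y\in C,\ t\geq1\}.
$$
It is convex and contains $C$.
A mapping $F\colon C\to\K(E)$ is \emph{weakly inward} if $Fx\subseteq\overline{I_C(x)}$ for every $x\in C$; in particular, every $F\colon C\to\K(C)$ is weakly inward.
Taking $h=1/t$, we see that for $v\in\overline{I_C(x)}$ and $\varepsilon>0$ there are $h\in(0,1]$ and $x'\in C$ such that
\begin{equation}
	\label{eq:inward}
	\|x'-(1-h)x-hv\|\leq h\varepsilon.
\end{equation}

The following standard observation is the main way in which compactness of the values is used.

\begin{lemma}
	\label{lem:center}
	Let $F\colon C\to\K(E)$ be $\alpha$-Lipschitz, let $\mathcal V$ be an ultrafilter on a set $I$, and let $x_i\in C$ and $y_i\in Fx_i$ for $i\in I$.
	Then for every $c\in C$ there is $a\in Fc$ such that
	$$
		\lim_{i\to\mathcal V}\|y_i-a\|\leq\alpha\lim_{i\to\mathcal V}\|x_i-c\|.
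	$$
\end{lemma}

\begin{proof}
	Choose $a_i\in Fc$ with $\|y_i-a_i\|\leq\alpha\|x_i-c\|$, and let $a$ be the norm limit of $(a_i)$ along $\mathcal V$ in the compact set $Fc$.
\end{proof}

Fix a free ultrafilter $\U$ on $\N=\{1,2,\dots\}$.
For a bounded function $\varphi\colon\N^{N+1}\to\mathbb R$, put
$$
	\Lim\varphi:=\lim_{n_N\to\U}\cdots\lim_{n_1\to\U}\lim_{n_0\to\U}\varphi(n_0,n_1,\dots,n_N).
$$
The order matters: \emph{variables with smaller indices go to infinity first}.
The functional $\Lim$ is the limit along an ultrafilter on $\N^{N+1}$, whose members we call \emph{large} sets.
If the variables are split into an initial segment $\mathbf m$ and a final segment $\mathbf n$, then $\Lim\varphi=\Lim_{\mathbf n}\Lim_{\mathbf m}\varphi(\mathbf m,\mathbf n)$.
Variables on which $\varphi$ does not depend may be omitted.
For bounded $u\colon\N^{N+1}\to E$, define
$$
	\|u\|_*:=\Lim\|u(\cdot)\|,
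	\qquad
	\rho(u):=\inf_{c\in C}\|u-c\|_*,
$$
where points of $E$ are regarded as constant functions.
Then $\|\cdot\|_*$ is a seminorm and $|\rho(u)-\rho(u')|\leq\|u-u'\|_*$.

The \emph{asymptotic radius} of a sequence $(z_m)$ in $C$ is
$$
	r(C,(z_m)):=\inf_{x\in C}\limsup_m\|z_m-x\|.
$$
Its \emph{asymptotic center} $A(C,(z_m))$ is the set of points at which the infimum is attained, and it is nonempty if $C$ is weakly compact.
A sequence is \emph{regular} if all its subsequences have the same asymptotic radius.
Every sequence in $C$ has a regular subsequence \cite[Chapter~15]{GoebelKirk1990}.

We use Ekeland's principle \cite{Ekeland1974} in the following form.

\begin{theorem}[Ekeland]
	\label{thm:ekeland}
	Let $\varphi\colon C\to[0,\infty)$ be continuous, $\lambda>0$ and $z\in C$.
	Then there is $y\in C$ such that $\lambda\|y-z\|\leq\varphi(z)$ and
	$\varphi(y')\geq\varphi(y)-\lambda\|y'-y\|$ for all $y'\in C$.
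\end{theorem}

A Banach space is \emph{superreflexive} if every Banach space finitely representable in it is reflexive or, equivalently, if it admits an equivalent uniformly convex norm.
Uniformly smooth spaces and uniformly nonsquare spaces are superreflexive; see \cite{Pisier2016}.
The only property of these spaces needed for the main theorem is the following inequality from \cite{Pisier1975}.

\begin{theorem}[Pisier]
	\label{thm:pisier}
	If $E$ is superreflexive, then there are $q\in[2,\infty)$ and $\kappa>0$ such that every finite martingale $f_0,\dots,f_M$ in $L_q([0,1);E)$ satisfies
	$$
		\Bigl(\sum_{i=1}^M\|f_i-f_{i-1}\|_{L_q}^q\Bigr)^{1/q}\leq\kappa\|f_M\|_{L_q}.
	$$
\end{theorem}

\section{Results}

Unless stated otherwise, $C$ is a nonempty bounded closed convex subset of a Banach space $E$, and $T\colon C\to\K(E)$ is nonexpansive and weakly inward.
Since $T(C)$ is bounded, we may fix $d\geq1$ with $\|x-v\|\leq d$ for all $x\in C$ and $v\in T(C)$.
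The function
$$
	\delta(x):=\dist(x,Tx)
$$
is $2$-Lipschitz and vanishes exactly on $\Fix T$.
A sequence $(z_m)$ in $C$ is an \emph{approximate fixed point sequence} if $\delta(z_m)\to0$.

\subsection{Approximate retractions}

We begin with contractions.
The existence part of the next lemma is due to Nadler \cite{Nadler1969} for self-mappings and to Lim \cite{Lim2000} in general.
For self-mappings the other assertions are also known; cf. \cite{Lim1985,SaintRaymond1994}.
We include a proof that covers the inward case.

\begin{lemma}[Contractions]
	\label{lem:contraction}
	Let $F\colon C\to\K(E)$ be weakly inward and $\alpha$-Lipschitz, where $0\leq\alpha<1$.
	Then $\Fix F$ is nonempty and compact, and
	$$
		\dist(z,\Fix F)\leq\frac{\dist(z,Fz)}{1-\alpha},\qquad z\in C.
	$$
\end{lemma}

\begin{proof}
	Put $\varphi(y):=\dist(y,Fy)$, fix $z\in C$ and $0<\lambda<1-\alpha$, and let $y$ be given by Theorem~\ref{thm:ekeland}.
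	Choose $v\in Fy$ with $\|v-y\|=\varphi(y)=:b$.
	For $\varepsilon>0$, inequality~\eqref{eq:inward} supplies $h\in(0,1]$ and $y'\in C$ with
	$$
		\|y'-y\|\leq h(b+\varepsilon),
		\qquad
		\|y'-v\|\leq(1-h)b+h\varepsilon.
	$$
	Since $\varphi(y')\leq\|y'-v\|+\alpha\|y'-y\|$, we get
	$$
		b-\lambda h(b+\varepsilon)\leq\varphi(y')\leq(1-h)b+h\varepsilon+\alpha h(b+\varepsilon).
	$$
	Hence $b\leq\varepsilon+(\alpha+\lambda)(b+\varepsilon)$, and letting $\varepsilon\to0$ gives $b=0$.
	Thus $y\in\Fix F$ and $\|y-z\|\leq\varphi(z)/\lambda$.
	Letting $\lambda\to1-\alpha$ proves the estimate.

	The set $\Fix F$ is closed because $\varphi$ is continuous.
	Let $(x_i)$ be a sequence in $\Fix F$, and consider the convex $1$-Lipschitz function $f(x):=\lim_{i\to\U}\|x_i-x\|$ on $E$.
	Fix $0<\eta<(1-\alpha)/2$.
	By Theorem~\ref{thm:ekeland}, there is $c\in C$ with $f(c')\geq f(c)-\eta\|c'-c\|$ for all $c'\in C$.
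	Lemma~\ref{lem:center}, applied with $y_i=x_i$, gives $v\in Fc$ such that $f(v)\leq\alpha f(c)$.
	In particular, $\|v-c\|\leq2f(c)$.
	For $\varepsilon>0$, choose $h$ and $c'$ for the pair $c,v$ as in~\eqref{eq:inward}.
	Then
	$$
		f(c)-\eta h(2f(c)+\varepsilon)\leq f(c')\leq(1-h)f(c)+h\alpha f(c)+h\varepsilon,
	$$
	so $(1-\alpha-2\eta)f(c)\leq(1+\eta)\varepsilon$.
	Therefore $f(c)=0$, and a subsequence of $(x_i)$ converges to $c$.
\end{proof}

The next lemma is a set-valued counterpart of the approximation used in \cite[Theorem~3.1]{BW2014} and \cite[Lemma~3.2]{Borzdynski2026}.

\begin{lemma}[Approximate retractions]
	\label{lem:retractions}
	For $n\in\N$ and $x\in C$, put
	$$
		P_nx:=\Bigl\{y\in C:y\in\tfrac1nx+\bigl(1-\tfrac1n\bigr)Ty\Bigr\}.
	$$
	Then
	\begin{enumerate}[\upshape(a)]
		\item $P_n$ is a nonexpansive mapping from $C$ to $\K(C)$;
		\item $\delta(y)\leq d/n$ for every $y\in P_n(C)$;
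		\item $\dist(z,P_nx)\leq\|z-x\|+n\delta(z)$ for all $x,z\in C$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	The mapping $F_xy:=\frac1nx+(1-\frac1n)Ty$ is compact-valued and $(1-\frac1n)$-Lipschitz.
	It is weakly inward, because $\overline{I_C(y)}$ is convex and contains both $x$ and $Ty$.
	By Lemma~\ref{lem:contraction}, the set $P_nx=\Fix F_x$ is nonempty and compact, and
	\begin{equation}
		\label{eq:stability}
		\dist(z,P_nx)\leq n\dist(z,F_xz),\qquad z\in C.
	\end{equation}
	Since $\dist(z,F_xz)\leq\frac1n\|z-x\|+\delta(z)$, this gives (c).

	Let $y\in P_nx$, say $y=\frac1nx+(1-\frac1n)v$ with $v\in Ty$.
	Then $\|y-v\|=\frac1n\|x-v\|$, which gives (b).
	For $x'\in C$, the same $v$ shows that $\dist(y,F_{x'}y)\leq\frac1n\|x-x'\|$.
	Hence $\dist(y,P_nx')\leq\|x-x'\|$ by~\eqref{eq:stability}, and (a) follows.
\end{proof}

\begin{definition}
	For $x\in C$, put
	$$
		g(x):=\sup_{\varepsilon>0}\dist\bigl(x,\{y\in C:\delta(y)\leq\varepsilon\}\bigr).
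	$$
\end{definition}

The sets in this definition are nonempty by Lemma~\ref{lem:retractions}, so $g$ is finite.
Since $\delta$ is $2$-Lipschitz, we have $\delta\leq2g$.
Moreover, for each $x\in C$ there is a sequence $(z_m)$ in $C$ such that
\begin{equation}
	\label{eq:realize}
	\delta(z_m)\leq1/m,
	\qquad
	\lim_m\|z_m-x\|=g(x).
\end{equation}

\begin{lemma}[Descent]
	\label{lem:descent}
	Let $\lambda\in(0,1)$ and $L>0$.
	Suppose that for every $x\in C$ with $g(x)>0$ there is $x'\in C$ such that
	$$
		g(x')\leq\lambda g(x),
		\qquad
		\|x'-x\|\leq Lg(x).
	$$
	Then $\Fix T\neq\varnothing$, and $\dist(x,\Fix T)\leq Lg(x)/(1-\lambda)$ for every $x\in C$.
\end{lemma}

\begin{proof}
	If $g(x)=0$, the two inequalities hold with $x'=x$.
	Put $x_0:=x$ and $x_{i+1}:=x_i'$.
	Then $g(x_i)\leq\lambda^ig(x)$ and $\|x_{i+1}-x_i\|\leq L\lambda^ig(x)$.
	Thus $(x_i)$ converges to some $y\in C$ with $\|y-x\|\leq Lg(x)/(1-\lambda)$.
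	Since $\delta(x_i)\leq2g(x_i)\to0$, we have $\delta(y)=0$.
\end{proof}

\subsection{Superreflexive spaces}

We now apply the approximate retractions in succession, preceding each of them by a short step towards a given point $x$.
Part (c) of the following lemma is the central estimate of the paper.
It holds in every Banach space.

\begin{lemma}[Prediction]
	\label{lem:path}
	Let $x\in C$ and $r:=g(x)$, and let $N\geq2$ be an integer.
	There are functions $z_0,\dots,z_N\colon\N^{N+1}\to C$ such that $z_k$ depends only on $n_0,\dots,n_k$ and the following hold.
	\begin{enumerate}[\upshape(a)]
		\item $\delta(z_k(n_0,\dots,n_k))\leq d/n_k$ for $0\leq k\leq N$.
		\item $\|z_0-x\|_*=r$, and for $1\leq k\leq N$,
		$$
			\|z_k-x\|_*\leq\mathrm er,
			\qquad
			\|z_k-z_{k-1}\|_*\leq\mathrm er/N.
		$$
		\item If $0\leq j<k\leq N$ and $u\colon\N^{N+1}\to E$ is bounded and depends only on $n_0,\dots,n_j$, then
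		$$
			\rho(z_k)\leq\bigl(1-\tfrac1N\bigr)^{k-j}\rho(z_j)+2\|z_k-u\|_*.
		$$
	\end{enumerate}
\end{lemma}

\begin{proof}
	Put $s:=1/N$ and
	$$
		Q_ny:=P_n\bigl((1-s)y+sx\bigr),\qquad y\in C,\ n\in\N.
	$$
	Each $Q_n\colon C\to\K(C)$ is $(1-s)$-Lipschitz.
	Let $(z_0(n_0))_{n_0\in\N}$ be a sequence satisfying~\eqref{eq:realize}.
	Inductively, let $z_k(n_0,\dots,n_k)$ be a point of the compact set
	$Q_{n_k}\bigl(z_{k-1}(n_0,\dots,n_{k-1})\bigr)$
	nearest to $z_{k-1}(n_0,\dots,n_{k-1})$.
	Then (a) follows from~\eqref{eq:realize} and Lemma~\ref{lem:retractions}(b).

	By (a) and Lemma~\ref{lem:retractions}(c), we have pointwise
	$$
		\|z_k-z_{k-1}\|\leq s\|z_{k-1}-x\|+\frac{d\,n_k}{n_{k-1}}.
	$$
	The limit in $n_{k-1}$ is taken while $n_k$ is fixed, so the last term contributes nothing, and
	$$
		\|z_k-z_{k-1}\|_*\leq s\|z_{k-1}-x\|_*.
	$$
	Since $\|z_0-x\|_*=r$, induction gives $\|z_k-x\|_*\leq(1+s)^kr\leq\mathrm er$.
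	This proves (b).

	For (c), write $\mathbf m=(n_0,\dots,n_j)$ and $\mathbf n=(n_{j+1},\dots,n_k)$, and put
	$$
		w:=\|z_k-u\|_*=\Lim_{\mathbf n}\Lim_{\mathbf m}\|z_k(\mathbf m,\mathbf n)-u(\mathbf m)\|.
	$$
	Let $\varepsilon>0$ and $c\in C$.
	We can fix \emph{one} tuple $\mathbf n^\circ=(n^\circ_{j+1},\dots,n^\circ_k)$ for which
	\begin{equation}
		\label{eq:frozen}
		\Lim_{\mathbf m}\|z_k(\mathbf m,\mathbf n^\circ)-u(\mathbf m)\|\leq w+\varepsilon.
	\end{equation}
	The composition $F:=Q_{n^\circ_k}\circ\dots\circ Q_{n^\circ_{j+1}}$ is a $(1-s)^{k-j}$-Lipschitz mapping from $C$ to $\K(C)$.
	It does not depend on $\mathbf m$, and $z_k(\mathbf m,\mathbf n^\circ)\in F(z_j(\mathbf m))$ for every $\mathbf m$.
	Lemma~\ref{lem:center} therefore gives $a\in Fc\subseteq C$ with
	$$
		\Lim_{\mathbf m}\|z_k(\mathbf m,\mathbf n^\circ)-a\|\leq(1-s)^{k-j}\|z_j-c\|_*.
	$$
	Since $u$ depends only on $\mathbf m$, this and~\eqref{eq:frozen} yield
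	$$
		\|u-a\|_*=\Lim_{\mathbf m}\|u(\mathbf m)-a\|\leq(1-s)^{k-j}\|z_j-c\|_*+w+\varepsilon.
	$$
	Consequently,
	$$
		\rho(z_k)\leq\|z_k-u\|_*+\|u-a\|_*\leq(1-s)^{k-j}\|z_j-c\|_*+2w+\varepsilon.
	$$
	Taking the infimum over $c$ and $\varepsilon$ completes the proof.
\end{proof}

The function $u$ will be obtained by linear extrapolation.
The next lemma is a form of the known principle that Lipschitz curves in superreflexive spaces are almost affine at some scale; cf. \cite{BJLPS1999}.
In fixed point theory, repeated subdivision was played off against superreflexivity in Maurey's theorem on isometries; see \cite{ELOS1983}.\begin{lemma}[Choice of scale]
	\label{lem:scale}
	Let $E$ be superreflexive, let $p\geq2$ be an integer, and let $\eta>0$.
	There is $M\in\N$ such that the following holds for $N:=p^M$.
	If $b>0$ and the bounded functions $z_0,\dots,z_N\colon\N^{N+1}\to E$ satisfy $\|z_k-z_{k-1}\|_*<b/N$ for $1\leq k\leq N$, then there is $\ell\in\{1,p,\dots,p^{M-1}\}$ with
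	$$
		\sum_{a\in J_\ell}\bigl\|z_{a+p\ell}-z_a-p(z_{a+\ell}-z_a)\bigr\|_*\leq\eta b,
	$$
	where $J_\ell:=\{0,p\ell,2p\ell,\dots,N-p\ell\}$.
\end{lemma}

\begin{proof}
	With $q$ and $\kappa$ as in Theorem~\ref{thm:pisier}, choose $M$ so that $p\kappa M^{-1/q}\leq\eta$.
	Put $\ell_i:=p^{M-i}$ for $0\leq i\leq M$.

	Consider first points $v_0,\dots,v_N\in E$ with $\|v_k-v_{k-1}\|\leq b/N$.
	Define $f_i\colon[0,1)\to E$ by
	$$
		f_i:=\frac N{\ell_i}(v_{a+\ell_i}-v_a)
		\quad\text{on }\Bigl[\frac aN,\frac{a+\ell_i}N\Bigr),
		\qquad a=0,\ell_i,\dots,N-\ell_i.
	$$
	By telescoping, $(f_i)_{i=0}^M$ is a martingale with respect to the $p$-adic partitions, and $\|f_M\|_{L_q}\leq b$.
	Let $1\leq i\leq M$ and $a\in J_{\ell_i}$, and put
	$$
		\Delta_{i,a}:=v_{a+p\ell_i}-v_a-p(v_{a+\ell_i}-v_a).
	$$
	On the interval $[a/N,(a+\ell_i)/N)$, of length $\ell_i/N$, the function $f_{i-1}-f_i$ equals $\frac N{p\ell_i}\Delta_{i,a}$.
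	For fixed $i$ these intervals are disjoint, so
	$$
		\sum_{a\in J_{\ell_i}}\|\Delta_{i,a}\|\leq p\|f_i-f_{i-1}\|_{L_1}\leq p\|f_i-f_{i-1}\|_{L_q}.
	$$
	H\"older's inequality and Theorem~\ref{thm:pisier} now give
	\begin{equation}
		\label{eq:scales}
		\frac1M\sum_{i=1}^M\sum_{a\in J_{\ell_i}}\|\Delta_{i,a}\|\leq p\kappa M^{-1/q}b\leq\eta b.
	\end{equation}

	By assumption, the points $v_k=z_k(\mathbf n)$ satisfy $\|v_k-v_{k-1}\|\leq b/N$ for all $k$ whenever $\mathbf n$ belongs to a certain large set.
	Apply $\Lim$ to~\eqref{eq:scales}, and take $\ell=\ell_i$ for an index $i$ at which the limit of the inner sum is smallest.
\end{proof}

\begin{theorem}[Superreflexive spaces]
	\label{thm:main}
	Let $C$ be a nonempty bounded closed convex subset of a superreflexive Banach space $E$.
	Then every weakly inward nonexpansive mapping $T\colon C\to\K(E)$ has a fixed point.
	In particular, every nonexpansive mapping $T\colon C\to\K(C)$ has a fixed point.
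\end{theorem}

\begin{proof}
	We verify the hypothesis of Lemma~\ref{lem:descent}.
	Let $x\in C$ with $r:=g(x)>0$.
	Take $N$ from Lemma~\ref{lem:scale} for $p=24$ and $\eta=1/48$, and take $z_0,\dots,z_N$ from Lemma~\ref{lem:path}.
	Since $\|z_k-z_{k-1}\|_*<3r/N$, Lemma~\ref{lem:scale} with $b=3r$ gives $\ell$ such that
	$$
		\sum_{a\in J_\ell}\|z_{a+p\ell}-u_a\|_*\leq\frac r{16},
		\qquad\text{where }u_a:=z_a+p(z_{a+\ell}-z_a).
	$$

	Put $\theta:=(1-1/N)^{(p-1)\ell}<1$ and fix $a\in J_\ell$.
	The function $u_a$ depends only on $n_0,\dots,n_{a+\ell}$.
	Thus Lemma~\ref{lem:path}(c) applies with $j=a+\ell$ and $k=a+p\ell$.
	Using also $\|z_{a+\ell}-z_a\|_*\leq3r\ell/N$, we obtain
	$$
		\begin{aligned}
			\rho(z_{a+p\ell})
			&\leq\theta\rho(z_{a+\ell})+2\|z_{a+p\ell}-u_a\|_*\\
			&\leq\theta\rho(z_a)+\frac{3r\ell}N+2\|z_{a+p\ell}-u_a\|_*.
		\end{aligned}
	$$
	Iterate this inequality over the $N/(p\ell)$ elements of $J_\ell$.
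	Since $\rho(z_0)\leq r$ and
	$$
		\theta^{N/(p\ell)}=\bigl(1-\tfrac1N\bigr)^{23N/24}\leq\mathrm e^{-23/24}<\tfrac12,
	$$
	it follows that
	$$
		\rho(z_N)<\frac r2+\frac{3r}{24}+\frac{2r}{16}=\frac{3r}4.
	$$

	Choose $x'\in C$ with $\|z_N-x'\|_*<3r/4$.
	For each $\varepsilon>0$, Lemma~\ref{lem:path}(a) shows that $\delta(z_N(\mathbf n))\leq\varepsilon$ on a large set, and we also have $\|z_N(\mathbf n)-x'\|<3r/4$ on a large set.
	Two large sets intersect, so $g(x')\leq3r/4$.
	Finally,
	$$
		\|x'-x\|\leq\|x'-z_N\|_*+\|z_N-x\|_*\leq4r.
	$$
	Lemma~\ref{lem:descent}, with $\lambda=3/4$ and $L=4$, gives a fixed point of $T$.
\end{proof}

\begin{remark}
	The proof also locates a fixed point.
	For every $x\in C$ and every approximate fixed point sequence $(z_m)$,
	$$
		\dist(x,\Fix T)\leq16\,g(x)\leq16\liminf_m\|z_m-x\|.
	$$
	The constant does not depend on $E$; the space affects only the number $N$ of steps.
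\end{remark}

\subsection{Extensions of the Kirk--Massa and Maurey theorems}

In \cite{KirkMassa1990,DL2003,DL2004}, convexity of the values is needed in order to apply a topological fixed point theorem inside an asymptotic center.
The mappings $P_n$ replace that step.

\begin{lemma}
	\label{lem:asymptotic}
	Let $(z_m)$ be a regular approximate fixed point sequence with $A(C,(z_m))\neq\varnothing$.
	Then $(z_m)$ has a subsequence whose asymptotic center contains an approximate fixed point sequence.
\end{lemma}

\begin{proof}
	Fix $x\in A(C,(z_m))$.
	By Lemma~\ref{lem:retractions}(c), there are $y_{m,n}\in P_nx$ with
	$$
		\|z_m-y_{m,n}\|\leq\|z_m-x\|+n\delta(z_m).
	$$
	The sets $P_nx$ are compact.
	A diagonal argument gives indices $m_1<m_2<\cdots$ such that, for each $n$, the sequence $(y_{m_i,n})_i$ converges to some $y_n\in P_nx$.
	By regularity,
	$$
		\limsup_i\|z_{m_i}-y_n\|\leq r(C,(z_m))=r(C,(z_{m_i})).
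	$$
	Thus $y_n\in A(C,(z_{m_i}))$, while $\delta(y_n)\leq d/n$.
\end{proof}

Condition (b) below is the Dom\'{\i}nguez--Lorenzo condition of \cite{DKK2006}, stated for a single set.
By \cite{DL2003}, it holds for every nonempty bounded closed convex subset of a nearly uniformly convex space.

\begin{theorem}[Nonconvex values]
	\label{thm:km}
	Let $C$ be a nonempty bounded closed convex subset of a Banach space $E$, and suppose that one of the following holds.
	\begin{enumerate}[\upshape(a)]
		\item For every sequence $(z_m)$ in $C$, the set $A(C,(z_m))$ is nonempty and compact.
		\item The set $C$ is weakly compact, and there is $\mu\in[0,1)$ such that every regular sequence $(z_m)$ in $C$ satisfies
		$$
			\inf_{c\in C}\ \sup_{y\in A(C,(z_m))}\|c-y\|\leq\mu\,r(C,(z_m)).
		$$
	\end{enumerate}
	Then every weakly inward nonexpansive mapping $T\colon C\to\K(E)$ has a fixed point.
	In particular, this is so whenever $E$ is nearly uniformly convex.
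\end{theorem}

\begin{proof}
	Fix $x\in C$ and a sequence $(z_m)$ satisfying~\eqref{eq:realize}.
	In both cases asymptotic centers are nonempty.
	Passing to a regular subsequence and then applying Lemma~\ref{lem:asymptotic}, we may assume that $(z_m)$ is regular and that $A:=A(C,(z_m))$ contains an approximate fixed point sequence $(y_n)$.

	In case (a), the sequence $(y_n)$ has a cluster point, which is a fixed point because $\delta$ is continuous.

	In case (b), fix $\lambda\in(\mu,1)$ and suppose that $g(x)>0$.
	Since $r(C,(z_m))\leq g(x)$, there is $x'\in C$ with $\|x'-y\|\leq\lambda g(x)$ for all $y\in A$.
	Taking $y=y_n$ gives $g(x')\leq\lambda g(x)$.
	Moreover,
	$$
		\|x'-x\|\leq\|x'-y_1\|+\limsup_m\bigl(\|y_1-z_m\|+\|z_m-x\|\bigr)\leq3g(x).
	$$
	Lemma~\ref{lem:descent} completes the proof.
\end{proof}

In $c_0$ a single step of length one half suffices.
As in Maurey's argument for single-valued mappings \cite{Maurey1981,ELOS1983}, we consider a metric midpoint of two approximate fixed point sequences.

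\begin{theorem}[The space $c_0$]
	\label{thm:c0}
	Let $C$ be a nonempty weakly compact convex subset of $c_0$ with its usual norm.
	Then every weakly inward nonexpansive mapping $T\colon C\to\K(c_0)$ has a fixed point.
\end{theorem}

\begin{proof}
	Fix $x\in C$, put $r:=g(x)$, and take $(z_m)$ as in~\eqref{eq:realize}.
	Let $w(m,n)$ be a point of $P_n(\frac12z_m+\frac12x)$ nearest to $z_m$.
	Apply Lemma~\ref{lem:retractions}(c), and apply Lemma~\ref{lem:center} with $c=x$ to the mapping $y\mapsto P_n(\frac12y+\frac12x)$.
	For each $n$ this gives $y_n\in C$ such that
	\begin{equation}
		\label{eq:midpoint}
		\lim_{m\to\U}\|w(m,n)-z_m\|\leq\frac r2,
		\qquad
		\lim_{m\to\U}\|w(m,n)-y_n\|\leq\frac r2.
	\end{equation}
	Let $z\in C$ be the weak limit of $(z_m)$ along $\U$.
	Let $x'\in C$ be the weak limit of $w$ along the ultrafilter of large subsets of $\N^2$, with $m$ as the first variable.

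	Write $v[i]$ for the $i$-th coordinate of $v\in c_0$.
	Given $\varepsilon>0$, choose $i_0$ such that $|z[i]|\leq\varepsilon$ and $|x'[i]|\leq\varepsilon$ for $i>i_0$.
	For fixed $n$, choose $i_1>i_0$ such that $|y_n[i]|\leq\varepsilon$ for $i>i_1$.
	Use the first inequality in~\eqref{eq:midpoint} on the finitely many coordinates $i_0<i\leq i_1$, where $z_m[i]\to z[i]$ along $\U$, and use the second on the coordinates $i>i_1$.
	We obtain
	$$
		\lim_{m\to\U}\ \sup_{i>i_0}\bigl|w(m,n)[i]-x'[i]\bigr|\leq\frac r2+2\varepsilon
		\qquad\text{for every }n.
	$$
	On the other hand, $\Lim\max_{i\leq i_0}|w[i]-x'[i]|=0$.
	Since $\varepsilon$ was arbitrary, $\|w-x'\|_*\leq r/2$.

	As $\delta(w(m,n))\leq d/n$, it follows that $g(x')\leq r/2$.
	By~\eqref{eq:midpoint} we also have $\|w-x\|_*\leq3r/2$, and hence $\|x'-x\|\leq2r$.
	Now apply Lemma~\ref{lem:descent}.
\end{proof}

Our last result combines the above with \cite[Corollary~3.13]{Borzdynski2026}.
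That corollary concerns a nonempty weakly compact convex set $C$ all of whose nonempty closed convex subsets have the fixed point property for single-valued nonexpansive mappings.
For an action of an elementary amenable group on $C$ by nonexpansive mappings, it provides a nonexpansive retraction of $C$ onto the common fixed point set that maps every closed convex invariant subset into itself.
See \cite{NananDhompongsa2011} for an earlier result of the following kind, for commuting families.

\begin{corollary}
	\label{cor:common}
	Let $E$ be superreflexive, nearly uniformly convex, or equal to $c_0$, and let $C\subseteq E$ be nonempty, weakly compact and convex.
	\begin{enumerate}[\upshape(a)]
		\item If $D$ is a nonexpansive retract of $C$, then every nonexpansive $T\colon D\to\K(D)$ has a fixed point.
		\item Let an elementary amenable group $G$ act on $C$ by nonexpansive mappings $S_\gamma$, $\gamma\in G$.
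		Let $T\colon C\to\K(C)$ be nonexpansive with convex values, and suppose that $S_\gamma(Tx)\subseteq T(S_\gamma x)$ for all $\gamma\in G$ and $x\in C$.
		Then there is $x\in C$ with $S_\gamma x=x\in Tx$ for every $\gamma\in G$.
	\end{enumerate}
\end{corollary}

\begin{proof}
	For (a), choose a nonexpansive retraction $R\colon C\to D$.
	By Theorem~\ref{thm:main}, \ref{thm:km} or~\ref{thm:c0}, there is $x\in C$ with $x\in T(Rx)$.
	Then $x\in D$, so $Rx=x$ and $x\in Tx$.

	For (b), the same theorems show that every nonempty closed convex subset of $C$ has the fixed point property.
	Let $R$ be the retraction onto the common fixed point set $D$ given by \cite[Corollary~3.13]{Borzdynski2026}.
	The mapping $x\mapsto R(Tx)$ from $D$ to $\K(D)$ is nonexpansive, although its values need not be convex.
	By (a), there is $x\in D$ with $x\in R(Tx)$.
	Since $x\in D$, the closed convex set $Tx$ is invariant under every $S_\gamma$.
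	Therefore $x\in R(Tx)\subseteq Tx$.
\end{proof}

\subsection{Further directions}

Superreflexivity enters the proof of Theorem~\ref{thm:main} only through Lemma~\ref{lem:scale}.
Reflexivity alone does not suffice for that step, because the length $N$ of the path has to be chosen before the path is constructed.
In view of \cite{OpenAI2026}, it is natural to ask the following.

\begin{question}
	Does Theorem~\ref{thm:main} hold in every reflexive Banach space?
\end{question}

Theorems~\ref{thm:main} and~\ref{thm:c0} show that weak normal structure is not necessary for the set-valued fixed point property.
Whether it is sufficient, the question discussed in \cite{DG2010}, is not answered by our results.
Lemma~\ref{lem:asymptotic} places approximate fixed points in one asymptotic center, but we do not know how to keep them in several centers at once.

\begin{question}
	Let $C$ be a nonempty weakly compact convex set with normal structure, or even with uniform normal structure.
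	Does every nonexpansive mapping $T\colon C\to\K(C)$ have a fixed point?
\end{question}

\begin{thebibliography}{99}

\bibitem{BJLPS1999} S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman, \emph{Affine approximation of Lipschitz functions and nonlinear quotients}, Geom. Funct. Anal. 9 (1999), 1092--1127.

\bibitem{Borzdynski2026} S. Borzdy\'nski, \emph{Lau's fixed point problem for elementary amenable groups and finite left amenable semigroups}, preprint, 2026, arXiv:2611.19666.

\bibitem{BW2014} S. Borzdy\'nski and A. Wi\'snicki, \emph{A common fixed point theorem for a commuting family of weak$^*$ continuous nonexpansive mappings}, Studia Math. 225 (2014), 173--181.

\bibitem{Bruck1973} R. E. Bruck, \emph{Properties of fixed-point sets of nonexpansive mappings in Banach spaces}, Trans. Amer. Math. Soc. 179 (1973), 251--262.

\bibitem{DDKKP2006} S. Dhompongsa, T. Dom\'{\i}nguez Benavides, A. Kaewcharoen, A. Kaewkhao and B. Panyanak, \emph{The Jordan--von Neumann constants and fixed points for multivalued nonexpansive mappings}, J. Math. Anal. Appl. 320 (2006), 916--927.

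\bibitem{DKK2006} S. Dhompongsa, A. Kaewcharoen and A. Kaewkhao, \emph{The Dom\'{\i}nguez--Lorenzo condition and multivalued nonexpansive mappings}, Nonlinear Anal. 64 (2006), 958--970.

\bibitem{DG2007} T. Dom\'{\i}nguez Benavides and B. Gavira, \emph{The fixed point property for multivalued nonexpansive mappings}, J. Math. Anal. Appl. 328 (2007), 1471--1483.

\bibitem{DG2010} T. Dom\'{\i}nguez Benavides and B. Gavira, \emph{Does Kirk's theorem hold for multivalued nonexpansive mappings?}, Fixed Point Theory Appl. 2010, Article ID 546761.

\bibitem{DL2003} T. Dom\'{\i}nguez Benavides and P. Lorenzo Ram\'{\i}rez, \emph{Fixed-point theorems for multivalued non-expansive mappings without uniform convexity}, Abstr. Appl. Anal. 2003, no. 6, 375--386.

\bibitem{DL2004} T. Dom\'{\i}nguez Benavides and P. Lorenzo Ram\'{\i}rez, \emph{Asymptotic centers and fixed points for multivalued nonexpansive mappings}, Ann. Univ. Mariae Curie-Sk\l odowska Sect. A 58 (2004), 37--45.

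\bibitem{Ekeland1974} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{ELOS1983} J. Elton, P.-K. Lin, E. Odell and S. Szarek, \emph{Remarks on the fixed point problem for nonexpansive maps}, Contemp. Math. 18 (1983), 87--120.

\bibitem{GLM2006} J. Garc\'{\i}a-Falset, E. Llorens-Fuster and E. M. Mazcu\~n\'an-Navarro, \emph{Uniformly nonsquare Banach spaces have the fixed point property for nonexpansive mappings}, J. Funct. Anal. 233 (2006), 494--514.

\bibitem{GoebelKirk1990} K. Goebel and W. A. Kirk, \emph{Topics in Metric Fixed Point Theory}, Cambridge University Press, 1990.

\bibitem{KirkMassa1990} W. A. Kirk and S. Massa, \emph{Remarks on asymptotic and Chebyshev centers}, Houston J. Math. 16 (1990), 357--364.

\bibitem{LamiDozo1973} E. Lami Dozo, \emph{Multivalued nonexpansive mappings and Opial's condition}, Proc. Amer. Math. Soc. 38 (1973), 286--292.

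\bibitem{Lim1974} T.-C. Lim, \emph{A fixed point theorem for multivalued nonexpansive mappings in a uniformly convex Banach space}, Bull. Amer. Math. Soc. 80 (1974), 1123--1126.

\bibitem{Lim1985} T.-C. Lim, \emph{On fixed point stability for set-valued contractive mappings with applications to generalized differential equations}, J. Math. Anal. Appl. 110 (1985), 436--441.

\bibitem{Lim2000} T.-C. Lim, \emph{A fixed point theorem for weakly inward multivalued contractions}, J. Math. Anal. Appl. 247 (2000), 323--327.

\bibitem{Maurey1981} B. Maurey, \emph{Points fixes des contractions de certains faiblement compacts de $L^1$}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. VIII, \'Ecole Polytechnique, Palaiseau, 1981.

\bibitem{Nadler1969} S. B. Nadler, \emph{Multi-valued contraction mappings}, Pacific J. Math. 30 (1969), 475--488.

\bibitem{NananDhompongsa2011} N. Nanan and S. Dhompongsa, \emph{A common fixed point theorem for a commuting family of nonexpansive mappings one of which is multivalued}, Fixed Point Theory Appl. 2011, Article 54.

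\bibitem{OpenAI2026} OpenAI, \emph{Fixed points of nonexpansive maps in reflexive Banach spaces}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Pisier1975} G. Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. 20 (1975), 326--350.

\bibitem{Pisier2016} G. Pisier, \emph{Martingales in Banach Spaces}, Cambridge University Press, 2016.

\bibitem{Reich1983} S. Reich, \emph{Some problems and results in fixed point theory}, Contemp. Math. 21 (1983), 179--187.

\bibitem{SaintRaymond1994} J. Saint Raymond, \emph{Multivalued contractions}, Set-Valued Anal. 2 (1994), 559--571.

\bibitem{WisnickiWosko2007} A. Wi\'snicki and J. Wo\'sko, \emph{Banach ultrapowers and multivalued nonexpansive mappings}, J. Math. Anal. Appl. 326 (2007), 845--857.

\bibitem{Xu2000} H.-K. Xu, \emph{Metric fixed point theory for multivalued mappings}, Dissertationes Math. 389 (2000).

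\end{thebibliography}

\end{document}
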